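# The Aharonov–Bohm effect and the inverse spectral problem for gauge fields in dispersing billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that on a generic torus with convex obstacles and finite horizon, one Dirichlet spectrum determines every smooth Yang–Mills potential and every smooth electric potential, up to gauge transformations and time reversal. The rank and the size of the field are arbitrary, and the asymptotics of the eigenvalues suffice. In particular all abelian and non-abelian Aharonov–Bohm holonomies are determined. The proof shows that, on every such table, the Wilson loops along periodic billiard trajectories determine the connection. We also obtain spectral uniqueness in a class of bounded plane domains.

## §1. Introduction

Let $L\subset\mathbb R^2$ be a lattice. Let $\Omega$ be obtained from $\mathbb R^2/L$ by removing the interiors of finitely many disjoint convex obstacles with smooth boundaries of curvature $\kappa>0$. Assume that the horizon is finite: every straight line meets the interior of an obstacle. We call $\Omega$ a *table*. On $L^2(\Omega;\mathbb C^n)$ consider
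$$H_{A,V}=-(\partial_{x_1}+A_1)^2-(\partial_{x_2}+A_2)^2+V \tag{1}$$
with Dirichlet conditions, and let $\lambda_1\le\lambda_2\le\cdots$ be its eigenvalues. Here $A_1,A_2$ are skew-Hermitian matrices and $V$ is a real scalar, all smooth up to the boundary. Every complex vector bundle over $\Omega$ is trivial, so this covers all unitary connections. For $n=1$ it is the magnetic Schrödinger operator.

The spectrum does not change under a gauge transformation $A\mapsto g^{-1}Ag+g^{-1}dg$, $g:\Omega\to U(n)$. Nor does it change under time reversal, which replaces $A$ by its complex conjugate $\bar A$. For a path $c$, let $P_A(c)$ be the parallel transport, obtained by solving
$$\dot P=-(A\cdot\dot c)P,\qquad P(0)=I. \tag{2}$$

Aharonov and Bohm [AB] discovered that $P_A$ has observable consequences even where the field vanishes, and Wu and Yang [WY] formulated the non-abelian effect. Helffer [H] found the effect in a ground state energy. Eskin and Ralston [ER] found it in spectral asymptotics: for zero field they recovered the cosine of the flux in an annular domain, and the cosines of two fluxes on a torus.

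The general question is whether the spectrum determines $A$ up to gauge. There are results for flat tori under symmetry assumptions [G], [ER1], and for scalar potentials on closed Anosov manifolds [GK], [DF]. In higher rank, Cekić and Lefeuvre [CL1], [CL2] proved uniqueness on closed Anosov manifolds near generic connections, and for flat connections, sums of line bundles, small curvature or low rank, under suitable geometric hypotheses. In domains with obstacles, Yang–Mills potentials have been studied through boundary measurements [E].

In this paper we answer the question on generic tables, with no restriction on $A$. A *closed ray* is a periodic billiard trajectory, possibly traversed several times. It passes straight through points of tangency, and it is *regular* if it has none. The length spectrum is *simple* if two closed rays of equal length always coincide up to reversal. This holds for generic tables (Lemma 5.1).

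**Theorem 1.** *Let $\Omega$ have simple length spectrum. For two operators $H_{A,V}$ and $H_{A',V'}$ of rank $n$ the following are equivalent:*

(i) *$\lambda_j=\lambda_j'$ for all $j$;*

(ii) *$\lambda_j-\lambda_j'=o(1/j)$ as $j\to\infty$;*

(iii) *$V=V'$, and $A\oplus\bar A$ is gauge equivalent to $A'\oplus\bar A'$.*

The main step needs no genericity. Let $\mathcal U$ be any nonempty open set of unit vectors at $\partial\Omega$ pointing into $\Omega$.

**Theorem 2.** *Let $\Omega$ be any table.*

(a) *If $\operatorname{tr}P_A(\gamma)=\operatorname{tr}P_{A'}(\gamma)$ for all regular closed rays $\gamma$ passing through $\mathcal U$, then $A$ and $A'$ are gauge equivalent.*

(b) *If a smooth real function $f$ has integral zero over all these rays, then $f=0$.*

The analogue of (a) fails on closed negatively curved surfaces, which carry nontrivial connections with trivial holonomy along every closed geodesic (Paternain [P]). Here the reflecting boundary excludes such examples. In the final section we carry Theorem 1 over to bounded plane domains with holes (Theorem 3).

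**Remark 1.1.** Decomposing the holonomy into irreducible parts, (iii) says that $V=V'$ and, up to gauge, $A=A^{(1)}\oplus A^{(2)}$ and $A'=A^{(1)}\oplus\overline{A^{(2)}}$. Either summand may be absent. For $n=1$ the magnetic field and all fluxes modulo $2\pi$ are therefore determined up to one common sign. That sign can never be recovered, because complex conjugation intertwines $H_{A,V}$ and $H_{\bar A,V}$ for every real $V$. This also answers the question at the end of [ER], in the negative.

**Remark 1.2.** The proof depends on dispersing dynamics. It does not apply to the annular domains of [ER], whose outer boundary is convex. We do not treat matrix-valued $V$.

## §2. Invariants from the wave trace

In the covering plane, a closed ray minimizes length among periodic polygons with vertices in the same sequence of solid obstacles. Indeed, length is a convex function of the vertices, and the reflection law is the first order condition. So the sequence of obstacles determines the length, and the set of lengths is discrete.

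Adding a constant to $V$, we may assume $\lambda_1>0$. Let $\gamma$ be a regular closed ray of length $T$, and suppose that no other closed ray, except its reverse, has this length. Choose $\rho$ with $\hat\rho\in C_0^\infty$ equal to $1$ near $T$ and supported close to $T$. The trace formula gives, as $\omega\to+\infty$,
$$\sum_j\rho(\omega-\sqrt{\lambda_j})=c_\gamma e^{i\omega T}\Big(\operatorname{Re}\operatorname{tr}P_A(\gamma)+d_\gamma(A,V)\,\omega^{-1}+O(\omega^{-2})\Big), \tag{3}$$
where $c_\gamma\neq0$ depends only on $\Omega$ and $\gamma$, and
$$d_\gamma(A,V+f)-d_\gamma(A,V)=-\frac i2\operatorname{Re}\operatorname{tr}P_A(\gamma)\int_\gamma f. \tag{4}$$

This is the formula of Guillemin and Melrose [GM] (see also [PS]) for a nondegenerate transversally reflected ray. All regular closed rays here are hyperbolic, hence nondegenerate. We recall how $A$ and $V$ enter.

Propagation of singularities [MS] localizes the trace to $\gamma$ and its reverse. That step is insensitive to lower order terms, and holds for systems with scalar principal part (cf. [Ta]). Near $\gamma$ one uses reflected waves $e^{i\omega(\phi-t)}(a_0+\omega^{-1}a_1+\cdots)$, whose phases do not depend on $A$ or $V$. The transport equations are
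$$\mathcal La_0=0,\qquad 2i\mathcal La_1=(\partial_t^2+H_{A,V})a_0,\qquad \mathcal L=\partial_t+\nabla\phi\cdot(\nabla+A)+\tfrac12\Delta\phi,$$
and the amplitudes change sign at each reflection.

Thus $a_0$ is the amplitude for $A=0$ multiplied by parallel transport. The reversed ray has the same geometric factor and the inverse holonomy, which gives the real part in (3). Adding $f$ to $V$ adds $-\frac i2(\int f)a_0$ to $a_1$, with the integral taken along the ray. This gives (4).

Under hypothesis (ii), Weyl's law gives $\sqrt{\lambda_j}-\sqrt{\lambda_j'}=o(j^{-3/2})$. Only $O(\omega^2)$ terms in (3) have $\sqrt{\lambda_j}\le2\omega$, so the two sums differ by $o(\omega^{-1})$. Hence
$$\operatorname{Re}\operatorname{tr}P_A(\gamma)=\operatorname{Re}\operatorname{tr}P_{A'}(\gamma),\qquad d_\gamma(A,V)=d_\gamma(A',V'). \tag{5}$$

## §3. From Wilson loops to a transport equation

To treat both parts of Theorem 2 together, replace $A\cdot v$ in (2) by $a(x,v)=A(x)\cdot v+\Phi(x)$, where $\Phi$ is smooth and skew-Hermitian, and use unit speed. Write $v=(\cos\theta,\sin\theta)$. Let $\beta$ be the angle of the positively oriented tangent to $\partial\Omega$, so that $d\beta/ds=-\kappa$.

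**Proposition 3.1.** *Suppose that the transports $P,P'$ of $a,a'$ have equal traces along all regular closed rays through $\mathcal U$. Then there is a Lipschitz map $U:\Omega\times S^1\to U(n)$ with*
$$v\cdot\nabla_xU+aU-Ua'=0,\qquad U(x,\theta)=U(x,2\beta-\theta)\ \text{ for }x\in\partial\Omega. \tag{6}$$

This is a theorem of Livšic type [Li]. For Anosov flows the version with traces is in [CL1], following Parry [Pa] and Schmidt [Sc]. The difficulty here is that tangent rays make the collision map discontinuous.

Let $\mathcal M$ be the collision space, with arclength $s$ and reflection angle $\varphi\in[-\pi/2,\pi/2]$ as coordinates. Let $F$ be the collision map. We use the following facts from [CM, Chapters 2–6].

**(B1)** The probability measure $d\mu=c\cos\varphi\,ds\,d\varphi$ is $F$-invariant and ergodic.

**(B2)** For $k\in\mathbb Z$, let $S_k$ be the set of points having a tangency between collisions $0$ and $k$. It is a finite union of smooth curves, and $F^k$ is a diffeomorphism off $S_k$. In the interior of $\mathcal M$ these curves are decreasing for $k>0$ and increasing for $k<0$. So only countably many interior points have tangencies in both past and future.

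**(B3)** Almost every $x$ has homogeneous local stable and unstable manifolds $W^+(x)$ and $W^-(x)$. They are graphs with slopes in $[-C,-1/C]$ and $[1/C,C]$ respectively. For $k\ge0$, the maps $F^{\pm k}$ are continuous on $W^\pm(x)$ and contract it exponentially. If $r(x)$ is the distance from $x$ to the nearest endpoint of either curve, then $\mu\{r<\delta\}\le C\delta$.

**(B4)** Both laminations are absolutely continuous. In particular, for almost every pair $(x,y)$, the set $W^+(x)\cap W^-(y)$ avoids any given null set.

**(B5)** A transversal Jacobi field $J$ along a ray is continuous and piecewise linear. At a reflection $|J|=\cos\varphi\,|ds|$, and $J'$ jumps by $2\kappa J/\cos\varphi$. There is $b>0$ such that every ray without tangencies carries positive solutions $J^\pm$ with $\pm(J^\pm)'/J^\pm\le-b$.

We first prove a closing lemma in the spirit of Katok [Ka]. Let $h(x)$ be the minimum of $\cos\varphi(x)$, $\cos\varphi(Fx)$, and the distance from the segment joining $x$ to $Fx$ to all obstacles other than the two at its ends. Then $\mu\{h<t\}\le Ct$. Hence
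$$\mathcal P_\varepsilon=\{x:\ h(F^kx)\ge\varepsilon(1+|k|)^{-3/2}\text{ for all }k\in\mathbb Z\}$$
has measure at least $1-C\varepsilon$.

**Lemma 3.2.** *Fix $\varepsilon>0$. Suppose that $x,F^mx\in\mathcal P_\varepsilon$, $m\ge2$, and $|x-F^mx|\le\delta$, with $\delta$ small in terms of $\varepsilon$. Let $q_0,\dots,q_{m-1}$ be the successive reflection points of $x$. Then there is a regular closed ray with reflection points $p_0,\dots,p_{m-1}$ such that $\sum|p_k-q_k|\le C_\varepsilon\delta^{1/2}$.*

**Proof.** Lift to the plane, so that $q_k\in\partial O_k$ and $O_m=O_0+\ell$ with $\ell\in L$. Extend $q_0,\dots,q_{m-1}$ by $q_{k+m}=q_k+\ell$. Let $(p_k)$ minimize $\sum_{k=0}^{m-1}|p_{k+1}-p_k|$ subject to $p_k\in O_k$ and $p_{k+m}=p_k+\ell$.

Let $e_k$ and $e_k'$ be the unit directions of the sides $q_kq_{k+1}$ and $p_kp_{k+1}$. Put $w_k=p_k-q_k$ and $f_k=e_k'-e_k$. The reflection law gives
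$$e_k-e_{k-1}=b_kn_k+r_k,\qquad b_k=2\cos\varphi(F^kx),$$
where $n_k$ is the outer normal of $O_k$ at $q_k$. Here $r_k=0$ for $1\le k\le m-2$, and $r_0,r_{m-1}=O(\delta)$.

Minimality gives $(e_k'-e_{k-1}')\cdot w_k\ge0$, and strict convexity gives $n_k\cdot w_k\le-c|w_k|^2$. Also
$$f_k\cdot(w_{k+1}-w_k)=\tfrac12\big(|p_{k+1}-p_k|+|q_{k+1}-q_k|\big)|f_k|^2\ge c|f_k|^2.$$
So $I_k=f_k\cdot w_k$ satisfies
$$I_k-I_{k-1}\ge c\big(b_k|w_k|^2+|f_{k-1}|^2\big)-C|r_k|. \tag{7}$$

Set $E_k=b_k|w_k|^2+|f_k|^2$ and $T_j=\sum_{k=j}^{m-1-j}E_k$. Summing (7) over a period gives $T_0\le C\delta$. For $j\ge1$, sum (7) from $j+1$ to $m-1-j$, and use $|I_k|\le b_k^{-1/2}E_k$ at the two ends. Since $x$ and $F^mx$ lie in $\mathcal P_\varepsilon$, this gives
$$T_{j+1}\le C_\varepsilon(1+j)^{3/4}(T_j-T_{j+1}).$$
Therefore $T_j\le C_\varepsilon\delta\exp(-c_\varepsilon j^{1/4})$. With $d_k=\min(k,m-k)$, and after changing the constants, we obtain
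$$|w_k|+|f_k|\le C_\varepsilon\delta^{1/2}\exp(-c_\varepsilon d_k^{1/4}).$$

These bounds are summable. For small $\delta$ they are much smaller than $h(F^kx)\ge\varepsilon(1+d_k)^{-3/2}$. So the sides of $(p_k)$ miss all other obstacles, and $e_k'\ne e_{k-1}'$. Minimality now forces $p_k\in\partial O_k$, with $e_k'-e_{k-1}'$ a positive multiple of the outer normal. This is the law of transversal reflection. ∎

**Proof of Proposition 3.1.** Write $P_k(x)$ and $P_k'(x)$ for the transports from $x$ to $F^kx$.

*Step 1: a measurable solution.* Consider the cocycle $(P_1,P_1')$ with values in $U(n)\times U(n)$. By Zimmer's theorem on compact extensions [Z], there are a closed subgroup $K$ and a measurable map $g=(g_1,g_2)$ such that
$$g(Fx)^{-1}(P_1(x),P_1'(x))\,g(x)\in K,$$
and the resulting skew product on $\mathcal M\times K$ is ergodic.

Fix $\varepsilon$ so that $\mathcal P_\varepsilon$ meets a compact subset of $\mathcal U$ in positive measure. Let $(k_1,k_2)\in K$ and $\delta>0$. In that intersection choose a set $B$ of positive measure and diameter at most $\delta$, on which $g$ varies by at most $\delta$.

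By ergodicity of the skew product there are $x\in B$ and $m\ge2$ such that $F^mx\in B$ and $(P_m(x),P_m'(x))$ is within $C\delta$ of a conjugate of $(k_1,k_2)$. Transport along a segment is a Lipschitz function of its ends. Lemma 3.2 and the hypothesis therefore give $|\operatorname{tr}k_1-\operatorname{tr}k_2|\le C_\varepsilon\delta^{1/2}$.

Letting $\delta\to0$, we see that the two natural representations of $K$ have the same character. So there is $u_*\in U(n)$ with $k_1u_*=u_*k_2$ on $K$. Then $u=g_1u_*g_2^{-1}$ satisfies
$$u(F^kx)=P_k(x)u(x)P_k'(x)^{-1}\quad\text{a.e.} \tag{8}$$

*Step 2: bounded variation.* By Lusin's theorem, $u$ is continuous on a compact set of measure greater than $1/2$. Off a null set $Z$, (8) holds for all $k$, and both the forward and the backward orbit visit this compact set with frequency greater than $1/2$.

Suppose that $x,y\notin Z$ lie on one local stable or unstable manifold. Their orbits visit the compact set simultaneously infinitely often, in the direction in which they converge. In that direction (B3) gives
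$$|P_k(x)-P_k(y)|+|P_k'(x)-P_k'(y)|\le C|x-y|.$$
So (8) gives $|u(x)-u(y)|\le C|x-y|$.

If $r(x),r(y)\ge C_1|x-y|$, with $C_1$ large, then $W^+(x)$ and $W^-(y)$ cross within distance $C|x-y|$ of both points. By (B4), for almost every pair,
$$|u(x)-u(y)|\le C|x-y|\quad\text{whenever }\ r(x),r(y)\ge C_1|x-y|. \tag{9}$$

Let $u_\delta$ be a mollification of $u$ at scale $\delta$. Since $u$ is bounded, (9) gives
$$|\nabla u_\delta(x)|\le C\delta^{-5}\iint_{B(x,\delta)^2}|u(y)-u(z)|\,dy\,dz\le C+C\delta^{-3}\big|B(x,\delta)\cap\{r<2C_1\delta\}\big|.$$
Multiply by $\cos\varphi$, integrate over a compact part of the interior, and use (B3). Letting $\delta\to0$, we find that $u$ has locally bounded variation and
$$\int\cos\varphi\;d|Du|\le C. \tag{10}$$

We use standard properties of such functions [AFP, Chapter 3]. The density of the absolutely continuous part of $Du$ is the approximate differential of $u$. Almost every $x$ is a density point of $\{r\ge r(x)/2\}$, so (9) bounds this density by $C$.

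*Step 3: there is no singular part.* Let $\nu$ be the singular part of $Du$. Rotate its covector factor by a right angle, and write the result as $\tau|\nu|$. Here $\tau(x)\in T_x\mathcal M\otimes M_n(\mathbb C)$ has Hilbert–Schmidt norm one.

The rotated gradient of a function on the plane transforms under diffeomorphisms as a vector-valued measure. The factors $P_k,P_k'$ in (8) are unitary and smooth off $S_k$, so they do not affect the norm of the singular part. Thus, for Borel sets $E\subset\mathcal M\setminus S_k$,
$$|\nu|(F^kE)=\int_E|DF^k\tau|\,d|\nu|.$$
Together with (10) this gives
$$\int_{\mathcal M\setminus S_k}\cos\varphi(F^kx)\,|DF^k\tau(x)|\,d|\nu|(x)\le C\qquad(k\in\mathbb Z). \tag{11}$$

The integrand dominates the size, at the $k$-th reflection, of the Jacobi field of any real component of $\tau(x)$. By (B5), $|J|$ is convex, and a nonzero Jacobi field tends to infinity in at least one time direction. Fatou's lemma and (11) show that $|\nu|$ gives no mass to the points without tangencies.

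Next consider the points of $S_l$, $l>0$, with no tangency in the past. On a curve, $Du$ consists of its jump part, so $\tau$ is tangent to $S_l$ at $|\nu|$-almost every such point. The corresponding rays are all tangent to an obstacle, so the Jacobi field vanishes at a future time. It therefore tends to infinity in the past, and (11) excludes mass on these points too.

The case $l<0$ is symmetric. The remaining interior points form a countable set, which $|Du|$ does not charge. Hence $\nu=0$, and $u$ has a Lipschitz representative on $\mathcal M$.

*Step 4: extension to $\Omega\times S^1$.* Define $U=PuP'^{-1}$ by transport from the last reflection. By (8), $U$ satisfies (6) away from tangencies. It is locally Lipschitz off the finitely many surfaces swept out by rays leaving the boundary tangentially.

By (8), $U$ can equally be computed from any earlier reflection. A nearly tangent reflection changes the direction only slightly, so the flow is continuous across tangencies. Hence $U$ extends continuously across these surfaces. It remains to bound its gradient almost everywhere.

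Vary a ray on $[0,t]$ with Jacobi field $J$. The variation formula for parallel transport bounds the derivatives of $P$ and $P'$ by
$$C\Big(|J(0)|+|J(t)|+\int_0^t|J|\Big).$$
Let $z(t)$ be the ray starting at $z$, and take $J=J^+$ with $J^+(0)=1$, so that $J^+(t)\le e^{-bt}$. Differentiate the identity $U(z)=P^{-1}U(z(t))P'$ in this direction.

For almost every $z$ we may let $t\to\infty$ through times when $z(t)$ lies in a fixed compact set avoiding the boundary and the exceptional surfaces. At these times $|\nabla U|$ and $|(J^+)'/J^+|$ are bounded, so the term containing $\nabla U(z(t))$ tends to zero. Arguing in the same way with $J^-$, we get
$$|(v^\perp\cdot\nabla_x+B^\pm\partial_\theta)U|\le C,\qquad B^+\le-b<b\le B^-.$$
Subtraction gives $|\partial_\theta U|\le2C/(B^--B^+)\le C/b$, and then $|v^\perp\cdot\nabla_xU|\le3C$. Finally, (6) bounds $v\cdot\nabla_xU$. So $U$ is Lipschitz. ∎

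## §4. Solutions of the transport equation

We now prove Theorem 2. We expand in Fourier series in $\theta$, as in [GK]. Energy identities with a term from a reflecting boundary appear in [IS]. In negative curvature, such identities show that solutions have finite degree in $\theta$ [P], [GPSU]. Here the interior is flat and cannot absorb the curvature of $A$, so a further argument is needed.

For part (a), let $U$ be given by Proposition 3.1 with $\Phi=\Phi'=0$. Put $D_jw=\partial_{x_j}w+A_jw-wA_j'$. This is a unitary connection for the Hilbert–Schmidt product, and we extend it smoothly into the obstacles. Set
$$\partial=\tfrac12(D_1-iD_2),\qquad\bar\partial=\tfrac12(D_1+iD_2),\qquad X=e^{i\theta}\partial+e^{-i\theta}\bar\partial.$$
Then $XU=0$. Write $U=\sum u_k(x)e^{ik\theta}$. The $u_k$ are Lipschitz, $\sum\|u_k\|_{H^1}^2<\infty$, and (6) becomes
$$\partial u_{k-1}+\bar\partial u_{k+1}=0,\qquad u_{-k}=e^{2ik\beta}u_k\ \text{ on }\partial\Omega. \tag{12}$$

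Stokes' theorem gives
$$\|\partial w\|^2-\|\bar\partial w\|^2=\frac12\int_{\partial\Omega}\operatorname{Im}\langle D_sw,w\rangle\,ds-\frac12\int_\Omega\operatorname{Im}\langle[D_1,D_2]w,w\rangle\,dx. \tag{13}$$

**Lemma 4.1.** *For any unitary connection, $\partial$ and $\mathcal D_\zeta=\bar\partial+\zeta^2\partial$, $|\zeta|>1$, are injective from $H_0^1(\Omega)$ to $L^2(\Omega)$ and have closed range.*

**Proof.** On $H^1_0$, (13) gives $\|\bar\partial w\|\le\|\partial w\|+C\|w\|$. Hence $\|w\|_{H^1}\le C_\zeta(\|\mathcal D_\zeta w\|+\|w\|)$, and the range is closed.

An element of the kernel, extended by zero, solves the same equation on the torus. In a suitable linear complex coordinate this is a Cauchy–Riemann system with a term of order zero. Locally its solutions are holomorphic vectors multiplied by an invertible matrix. A solution vanishing on an obstacle is therefore zero. The same proof applies to $\partial$. ∎

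For $k\ge0$ let $y_k=(u_k,\overline{u_{-k}})$, and use the direct sum of $D$ and its conjugate. Then $\partial y_{k-1}+\bar\partial y_{k+1}=0$ for $k\ge1$. Subtract (13) for $u_{-k}$ from (13) for $u_k$. By (12) and $d\beta/ds=-\kappa$,
$$\|\partial y_k\|^2-\|\bar\partial y_k\|^2=\frac k2\int_{\partial\Omega}\kappa|y_k|^2\,ds+R_k,\qquad|R_k|\le C\|y_k\|^2. \tag{14}$$

Put $\Sigma_m=\sum_{k\ge m}\|y_k\|^2$. Since $\|\bar\partial y_k\|=\|\partial y_{k-2}\|$, the sum of (14) over $k=m+2,m+4,\dots$ telescopes. The boundary terms are nonnegative, so for $m\ge2$ we obtain
$$\|\partial y_m\|^2\le C\Sigma_{m+2},\qquad\|y_m\|_{H^1}^2\le C\Sigma_m,\qquad\sum_{k\ge m}\|y_k\|^2_{L^2(\partial\Omega)}\le\frac Cm\Sigma_m. \tag{15}$$

**Lemma 4.2.** *$\Sigma_m=0$ for large $m$.*

**Proof.** Suppose that all $\Sigma_m$ are positive. We first show that there are $N$ and $C$ such that, for large $m$,
$$\Sigma_{m+N}\le\tfrac12\Sigma_m,\qquad\Sigma_m\le C\Sigma_{m+1}. \tag{16}$$

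Every line reaches the boundary within a bounded time. Integration along lines therefore gives
$$\|W\|^2_{L^2(\Omega\times S^1)}\le C\big(\|XW\|^2+\|W\|^2_{L^2(\partial\Omega\times S^1)}\big).$$
Take $W=\sum\chi_ky_ke^{ik\theta}$, where $\chi_k$ is $0$ for $k\le m$, is $1$ for $k\ge m+N$, and is linear in between. The $k$-th coefficient of $XW$ is $(\chi_{k+1}-\chi_{k-1})\bar\partial y_{k+1}$. So (15) gives
$$\Sigma_{m+N}\le C(N^{-1}+m^{-1})\Sigma_m,$$
which proves the first inequality in (16).

If the second failed, then $\Sigma_{m+1}/\Sigma_m\to0$ along a subsequence. By (15) and Rellich's theorem, $y_m/\sqrt{\Sigma_m}$ would then have a limit point $w\in H_0^1$ with $\|w\|=1$ and $\partial w=0$. This contradicts Lemma 4.1.

By (15) and (16), along a subsequence of $m$ the limits
$$w_j=\lim y_{m+j}/\sqrt{\Sigma_m}\qquad(j\in\mathbb Z)$$
exist weakly in $H^1$ and strongly in $L^2$. They belong to $H_0^1$ and satisfy $\partial w_{j-1}+\bar\partial w_{j+1}=0$ for all $j$. Their $H^1$ norms decay exponentially as $j\to+\infty$ and grow at most exponentially as $j\to-\infty$. Moreover,
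$$\sum_{0\le j<N}\|w_j\|^2\ge\tfrac12. \tag{17}$$

Consider the $H^1_0$-valued series
$$w^+(\zeta)=\sum_{j\ge0}w_j\zeta^j,\qquad w^-(\zeta)=-\sum_{j<0}w_j\zeta^j.$$
The first converges in a disc of radius greater than $1$, and the second converges near infinity. By the recursion, both solve
$$\mathcal D_\zeta w=\bar\partial w_0+\zeta\,\bar\partial w_1. \tag{18}$$

By Lemma 4.1, near each point of $\{|\zeta|>1\}$ the operator $\mathcal D_\zeta$ has a bounded left inverse $Q_\zeta$ depending holomorphically on $\zeta$. Equation (18) is solvable exactly when $I-\mathcal D_\zeta Q_\zeta$ annihilates its right side. This is a holomorphic condition, and it holds near infinity. So (18) has a unique solution for every $|\zeta|>1$, and this solution is holomorphic in $\zeta$.

By uniqueness the solution agrees with $w^+$ and $w^-$ where they are defined. Thus $w^+$ extends to an entire function vanishing at infinity. Liouville's theorem gives $w^+=0$, contradicting (17). ∎

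**Proof of Theorem 2(a).** Suppose that $m\ge1$ is the largest index with $y_m\neq0$. The recursion gives $\partial y_m=0$. The coefficient of $e^{2im\theta}$ in the identity $U^*U=I$ is
$$u_{-m}^*u_m=0.$$
On the boundary $u_{-m}=e^{2im\beta}u_m$, so $u_m^*u_m=0$ there. Hence $y_m\in H_0^1$, and Lemma 4.1 gives $y_m=0$, a contradiction.

Therefore $U=u_0(x)$, and (6) reads $du_0+Au_0-u_0A'=0$. So $u_0$ is smooth, and it is the required gauge transformation. ∎

**Proof of Theorem 2(b).** Apply Proposition 3.1 with $n=1$, $a=if$ and $a'=0$. At boundary points $U(x,\cdot)$ is even about $\beta$, so it has winding number zero. By continuity the winding number is zero for every $x$.

Locally in $x$ we can thus write $U=e^{i\psi}$, with $\psi$ periodic in $\theta$ and unique modulo $2\pi$. The coefficients $\psi_k$, $k\neq0$, are globally defined. We have $v\cdot\nabla_x\psi=-f$. On the boundary, $\psi(\theta)-\psi(2\beta-\theta)$ takes values in $2\pi\mathbb Z$ and vanishes at $\theta=\beta$, so it is zero.

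Hence (14) holds for $y_k=(\psi_k,\overline{\psi_{-k}})$, $k\ge1$, with the trivial connection and $R_k=0$. Summing over $k=3,5,\dots$ gives $\partial y_1=0$. Then (14) for $k=1$ gives $\bar\partial y_1=0$. Consequently $f=-(\partial\psi_{-1}+\bar\partial\psi_1)=0$. ∎

## §5. Recovery of the potentials

**Proof of Theorem 1.** Put $B=A\oplus\bar A$ and $B'=A'\oplus\bar A'$. The spectrum of $H_{B,V}$ is that of $H_{A,V}$ with doubled multiplicities. So (iii) implies (i), and (i) clearly implies (ii).

Assume (ii). By (5), $\operatorname{tr}P_B(\gamma)=\operatorname{tr}P_{B'}(\gamma)$ for all regular closed rays. By Theorem 2(a), $B$ and $B'$ are gauge equivalent.

It follows that $H_{B,V}$ and $H_{B,V'}$ also satisfy (ii). Apply (4) and (5) to the $k$-th iterate of $\gamma$. This gives
$$k\operatorname{tr}\big(P_B(\gamma)^k\big)\int_\gamma(V-V')=0\qquad(k\ge1).$$
Some power of the unitary matrix $P_B(\gamma)$ is close to the identity, and so has nonzero trace. Thus $\int_\gamma(V-V')=0$, and Theorem 2(b) gives $V=V'$. ∎

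It remains to show that the hypothesis is generic. The argument adapts that of Petkov and Stoyanov [PS] for Euclidean domains.

**Lemma 5.1.** *Tables with simple length spectrum form a residual set in the $C^\infty$ topology.*

**Proof.** Suppose that closed rays $\gamma,\gamma'$ have equal length and do not coincide up to reversal. Divide them into segments between consecutive transversal reflections. A segment determines the whole ray, so they share no segment.

Let $p_1,\dots,p_r$ be lifts of their distinct points of transversal reflection. Equality of lengths reads
$$\sum_em_e\sqrt{Q_e}=0,\qquad Q_e=|p_a-p_b+\ell|^2, \tag{19}$$
where $e=(a,b,\ell)$ runs over the distinct segments and the integers $m_e$ are nonzero. Here $a\neq b$, because a segment cannot leave an obstacle transversally at $p$ and arrive at $p+\ell$.

Regard the $Q_e$ as polynomials in $(p_1,\dots,p_r)$. They are irreducible over $\mathbb R$ and pairwise nonproportional. Analytic continuation around a generic complex zero of one $Q_e$ changes the sign of that square root alone. So (19) does not hold identically on any open set, and it confines the positions to a countable union of submanifolds of positive codimension.

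The reflection law determines the normal at each $p_a$ from the positions. Hence the $r$ points together with their normals lie in a countable union of submanifolds of codimension at least $r+1$. There are countably many combinatorial possibilities for (19). By the multijet transversality theorem [GG], the $r$-dimensional family of $r$-tuples of distinct points on a generic boundary avoids all these submanifolds. ∎

## §6. The Aharonov–Bohm effect in plane domains

Let $R$ be a rectangle, and let $G$ be the group generated by the reflections in its sides. Take for $L$ the translation subgroup of $G$. Let $\Omega$ be a $G$-invariant table with obstacles covering the vertices of $R$, and let $\Omega_R$ be the part of the table inside $R$.

This is a bounded plane domain with any number of convex holes. Its outer boundary consists of straight *walls* and dispersing arcs, which meet at right-angled *corners*. A basic example is a square with four quarter discs and a central disc removed, with radii for which the horizon is finite. Below, "generic" means residual among $G$-invariant tables with given corners.

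**Theorem 3.** *For generic $\Omega_R$, statements (i), (ii) and (iii) of Theorem 1 are equivalent for the Dirichlet problem in $\Omega_R$, for all smooth potentials such that $V$, $V'$ and the curvatures of $A$, $A'$ vanish near the walls.*

No condition is imposed near the holes or on the holonomy around them.

**Proof.** The walls are disjoint arcs. After gauge transformations we may therefore assume that $A$ and $A'$ vanish near them. All potentials then extend by reflection to smooth $G$-invariant potentials on $\Omega$.

The Dirichlet problem in $\Omega_R$ is the restriction of (1) to functions that are odd under the reflections. Its wave trace is
$$\frac14\sum_{g\in G/L}(\det g)\operatorname{Tr}\big(g\cos t\sqrt{H_{A,V}}\big).$$
These traces are computed on the smooth table $\Omega$ as in §2, with the diagonal replaced by the graph of $g$. The rays that contribute are those closed modulo $G$, which are the closed rays of $\Omega_R$. Their lengths form a discrete set, since $g^2\in L$ for all $g\in G$.

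Let $\mathcal U$ be the open set of collisions whose next segment has no tangency, is not parallel to a wall, and has neither end at a corner. Let $\gamma$ be a regular closed ray of $\Omega_R$ containing such a segment $e$. Its lifts contribute equally to the trace. So (3) and (4) hold for $\gamma$, provided that no other closed ray, except its reverse, has the same length.

We claim that generically this proviso holds for every such $\gamma$. Repeat the proof of Lemma 5.1, taking as variables the reflection points other than corners, modulo $G$. The corners are constants. The segment $e$ contributes $Q_e=|p_a-gp_b|^2$ for some $g\in G$, and there are three cases.

- If $a\neq b$, the zero set of $Q_e$ determines $g$.
- If $a=b$ and $g$ is a half turn, then $Q_e=4|p_a-c|^2$. The center $c$ lies inside an obstacle, so it is not a corner.
- If $a=b$ and $g$ is a glide reflection, then $Q_e=4d(p_a)^2+l^2$. Here $d$ is the distance to the axis and $l\neq0$ is the glide length, so $Q_e$ determines $g$ up to inversion.

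When $a=b$, translations are excluded as before, and reflections are excluded because $e$ is not parallel to a wall. In all three cases $Q_e$ is irreducible over $\mathbb R$ and is not proportional to the polynomial of any other segment. So (19) is again nontrivial, and transversality on the open arcs and the holes proves the claim.

Every regular closed ray of $\Omega$ through $\mathcal U$ projects to such a ray $\gamma$, with the same holonomy and the same integral of $V-V'$. Under (ii), the proof in §5 and Theorem 2 therefore give (iii) on $\Omega$. Restricting the gauge transformation gives (iii) on $\Omega_R$. The other implications are proved as before. ∎
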